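\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[all]{xy}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\LFP}{\mathbf{Pr}}
\newcommand{\Tens}{\mathbf{Tens}}
\newcommand{\BrTens}{\mathbf{BrTens}}
\newcommand{\BrFus}{\mathbf{BrFus}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
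\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\bt}{\boxtimes}
\newcommand{\rZ}{\mathrm{Z}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\mop}{\otimes\mathrm{op}}
\newcommand{\bop}{\sigma\mathrm{op}}
\DeclareMathOperator{\Vect}{Vect}
\DeclareMathOperator{\sVect}{sVect}
\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\Cob}{Cob}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\alg}{Alg}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\pic}{pic}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\coev}{coev}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\defterm}[1]{\textbf{\emph{#1}}}

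\begin{document}
\title{Invertible braided tensor categories are Drinfeld centers after extension of coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a $\CC$-linear symmetric tensor category $\cE$, with $\End(\un)=\CC$, over which every invertible braided tensor category is a Drinfeld center. In particular every modular tensor category, whatever its Witt class or central charge, becomes the center of a fully dualizable $\cE$-linear tensor category. Through the cobordism hypothesis, this gives fully extended framed Reshetikhin--Turaev theories, all valued in one Morita $3$-category of tensor categories. More precisely, we determine the Picard spectrum of the Morita $4$-category of $\cE$-linear braided tensor categories. It is a connective cover of a shift of the Brown--Comenetz dual of the sphere, with homotopy groups $0$, $\ZZ/24$, $\ZZ/2$, $\ZZ/2$, $\CC^\times$. The main tool is a realization theorem which turns $2$-dualizable objects of an abstract symmetric monoidal $3$-category into tensor categories.
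\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Brochier, Jordan, Safronov and Snyder \cite{BJSS} showed that non-degenerate finite braided tensor categories are invertible in the Morita $4$-category $\BrTens$, and asked for the structure of its Picard groupoid. The class of a modular category in this groupoid is the anomaly of its Reshetikhin--Turaev theory. A trivialization of the class is a tensor category which that theory can assign to a point. In this paper we compute the Picard groupoid after replacing vector spaces by a larger symmetric tensor category with the same scalars. Over that category every anomaly can be trivialized.

\subsection{Main results}

As in \cite{BJSS}, tensor categories are locally presentable, their tensor products preserve colimits, and they need not be rigid. We work over $\CC$, with a cardinal bound explained in Section~\ref{sec:setup}. We call a symmetric tensor category $\cE$ \defterm{connected} if its unit is compact-projective and $\End(\un)=\CC$. Such a category contains $\Vect$ as a full subcategory. We write $\LFP_\cE$ for the $2$-category of $\cE$-module categories, and put
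\[\Tens_\cE=\alg_1(\LFP_\cE),\qquad \BrTens_\cE=\alg_2(\LFP_\cE).\]
Drinfeld centers $\rZ_1$ are taken in $\LFP_\cE$, so half-braidings are $\cE$-linear.

Let $I$ be the Brown--Comenetz dual of the sphere, characterized by $[X,I]=\Hom(\pi_0X,\CC^\times)$. The top homotopy group of the Picard spectrum $\pic(\BrTens_\cE)$ is $\pi_4=\CC^\times$, so this spectrum has a canonical map to $I[4]$. Our main result is:

\begin{theorem}\label{thm:main}
There is a connected symmetric tensor category $\cE$ for which the canonical map
\[\pic(\BrTens_\cE)\longrightarrow\tau_{\geq0}(I[4])\]
is an equivalence. Thus the homotopy groups $\pi_0,\dots,\pi_4$ of $\pic(\BrTens_\cE)$ are
\[0,\quad\ZZ/24,\quad\ZZ/2,\quad\ZZ/2,\quad\CC^\times.\]
\end{theorem}

The vanishing of $\pi_0$ concerns all invertible $\cE$-linear braided tensor categories, with no finiteness or rigidity assumption. For those which come from $\Vect$ it has the following consequence.

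\begin{theorem}\label{thm:RT}
Let $\cE$ be as in Theorem~\ref{thm:main}, and let $\cA$ be a non-degenerate finite braided tensor category.
\begin{enumerate}
\item There is an $\cE$-linear tensor category $\cC$ with a braided equivalence $\cA\bt\cE\simeq\rZ_1(\cC)$ which makes $\cC$ an invertible $1$-morphism $\cA\bt\cE\to\cE$. Up to equivalence there are exactly $24$ such $1$-morphisms.
\item If $\cA$ is semisimple, each such $\cC$ is a fully dualizable object of $\Tens_\cE$.
\end{enumerate}
\end{theorem}

By the cobordism hypothesis \cite{LurieTFT}, the category $\cC$ in (2) defines a fully extended framed $3$-dimensional TFT. Its value on the bounding circle is $\cA\bt\cE$. Its values on closed surfaces are finite-dimensional super vector spaces (Remark~\ref{rem:surfaces}), and its values on closed $3$-manifolds are complex numbers. It is in this sense that we call it a Reshetikhin--Turaev theory. We do not compare its numerical invariants with surgery formulas.

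A non-degenerate braided fusion category is the center of a fusion category only if its class in the Witt group vanishes \cite{DMNO}. That group has infinite rank, and extending coefficients to super vector spaces kills only a subgroup $\ZZ/16$ \cite{DNO}. There are further classes with no semisimple representative \cite{OU}. Freed and Teleman \cite{FT} proved that the Witt class obstructs topological boundary theories, for targets built over ordinary linear categories.

Two constructions of the value of a chiral theory on a point are closest to ours. Henriques \cite{Henriques} proposed categories of representations of based loop groups for Chern--Simons theory. Freed, Scheimbauer and Teleman \cite{FST} treated all non-degenerate braided fusion categories by formally adjoining new objects to the $3$-category of fusion supercategories. Their target has the units found in Theorem~\ref{thm:main}, but its new objects receive no non-zero morphism from the unit, and so are not tensor categories over its coefficients. Theorem~\ref{thm:RT} shows that it is enough to enlarge the $1$-category of vector spaces.

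The proposal that $I$ should be the Picard spectrum of a universal target for TFTs is due to Hopkins (see \cite{FH,FST}). Targets with this property in all dimensions appear in announced work of Johnson-Freyd and Reutter, and in the work of Scholze and Stefanich \cite{Scholze}. There, new objects may be adjoined at every categorical level. Theorem~\ref{thm:main} says that through dimension four the Morita categories of one ordinary symmetric tensor category suffice. Invertibility over a given symmetric base is studied in \cite{Decoppet,SVD}.

It is formal to trivialize an invertible object by adjoining new objects to a higher category. The difficulty is to turn the new objects into tensor categories. For this we prove the following general result, whose terms are defined in Section~\ref{sec:setup}. Here $\LFP^2_\cE$ is the $3$-category of $\cE$-linear presentable $2$-categories, which contains the $2$-category $\Mod_\cC$ of module categories over any $\cE$-linear tensor category $\cC$.

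\begin{theorem}\label{thm:realization}
Let $\cE$ be connected, let $\LFP^2_\cE\to\bR$ be a split map of rings, and let $V\in\bR$ be $2$-dualizable. There are an extension $\cE\to\cE'$, an $\cE'$-linear tensor category $\cC$, and a commutative square of rings
\[\xymatrix{\LFP^2_\cE\ar[r]\ar[d]&\bR\ar[d]\\ \LFP^2_{\cE'}\ar[r]&\bR'}\]
with conservative bottom arrow, such that $V$ and $\Mod_\cC$ become equivalent in $\bR'$.
\end{theorem}

The proof has two steps. First we adjoin to $V$ a boundary condition which generates it, using a lax colimit over a category of $1$-dimensional cobordisms. This categorifies the construction of Deligne's category $\operatorname{Rep}(GL_t)$ \cite{Deligne}. The endomorphisms of the boundary condition form an algebra $\cC$ in an abstract $2$-category. Then we make $\cC$ into an actual category by a categorified form of Wick's formula for normally ordered products. Both steps are explicit enough to show that the scalars do not change.

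\subsection{Conjectural extension to higher dimensions}

The criteria for dualizability and invertibility of $E_n$-algebras conjectured in \cite{BJSS} are now theorems \cite{Bustillo,SSS}. We expect that our result also extends to all dimensions.

\begin{conjecture}
There is a connected symmetric tensor category $\cE$ such that $\pic(\LFP^{n-1}_\cE)\simeq\tau_{\geq0}(I[n])$ for every $n\geq1$.
\end{conjecture}

Our method stops at dimension four because its first step needs a $2$-dualizable object and produces an algebra which is only known to be $1$-dualizable. To continue, one would need lax colimits over higher cobordism categories.

\section{Realization of dualizable objects}

This section proves Theorem~\ref{thm:realization}. Braided tensor categories and invertibility play no role until Section~\ref{sec:picard}.

\subsection{Categorical setup}\label{sec:setup}

Fix an uncountable regular cardinal $\kappa$. Let $\bP$ be the $\infty$-category of $\kappa$-compactly generated $\infty$-categories and functors preserving colimits and $\kappa$-compact objects. Its colimits and tensor products are those of presentable $\infty$-categories, and $\bP$ is itself a commutative algebra in $\bP$ \cite[Section 5.1]{StePres}, \cite{Aoki}. Its unit is the $\infty$-category $\Spc$ of spaces.

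We call a commutative algebra in $\bP$ a \defterm{ring}. If $R$ is a ring, so is $\LFP_R=\Mod_R(\bP)$, and commutative algebras in $\LFP_R$ are rings under $R$. We put $\LFP^0_R=R$ and $\LFP^{n+1}_R=\LFP_{\LFP^n_R}$. A \defterm{symmetric tensor category} is a ring under $\Vect$. It is an ordinary category, as are all its modules.

The cardinal only controls size. Any set of objects and morphisms of the $4$-category $\BrTens$ of \cite{BJSS} lies in $\BrTens_{\Vect}$ once $\kappa$ is large. We choose $\kappa$ so that this holds for $\BrFus$, and for non-degenerate finite braided tensor categories together with their invertibility data. Our results hold for every such $\kappa$.

A $\bP$-module in $\bP$ has an underlying $(\infty,2)$-category, whose Hom categories have countable colimits. These colimits are preserved by composition and by $\bP$-linear functors. Adjoints and $2$-dualizability refer to this structure. A dualizable object is $2$-dualizable exactly when its evaluation and coevaluation have right adjoints \cite[Theorem 2.14]{BJSS}. Dualizable objects of a ring are $\kappa$-compact.

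For an algebra $B$ in a ring $R$, let $\Mod_B=\Mod_B(R)\in\LFP_R$ denote its category of modules. We use the following facts from \cite[Sections 4.8.4--4.8.5]{HA}. The functor $B\mapsto\Mod_B$ is symmetric monoidal and preserves geometric realizations. Linear functors between module categories are given by bimodules. If $B$ is $\kappa$-compact as an object of $R$, then $\Mod_B$ is dualizable, with dual $\Mod_{B^\op}$ and dimension $\HH(B)=B\otimes_{B^e}B$. Induction along a map of such algebras has a right adjoint in $\LFP_R$, namely restriction.

\begin{definition}
A map of rings $i\colon R\to R'$ is \defterm{split} if it is fully faithful and its right adjoint $\Gamma$ is $R$-linear and preserves colimits.
\end{definition}

Thus $\cE$ is connected precisely when $\Vect\to\cE$ is split. If the right adjoint is linear, full faithfulness amounts to $\Gamma(\un)\simeq\un$. A ring map which is the inclusion of a direct summand of $R$-modules is split.

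\begin{definition}
An \defterm{extension} is a map $\cE\to\cE'$ of connected symmetric tensor categories whose right adjoint preserves colimits.
\end{definition}

\begin{lemma}\label{lem:split}
Let $R\to R'$ be split, with right adjoint $\Gamma$.
\begin{enumerate}
\item For every ring map $R\to S$, the map $S\to S\otimes_RR'$ is split.
\item Base change $\LFP_R\to\LFP_{R'}$ is conservative.
\item For every commutative algebra $E$ in $R'$, the map $\Mod_{\Gamma E}(R)\to\Mod_E(R')$ is split.
\end{enumerate}
\end{lemma}
\begin{proof}
An $R$-linear adjunction of colimit-preserving functors with invertible unit remains one after tensoring with any $R$-module. This gives (1). It also makes each $N\in\LFP_R$ a natural retract of $N\otimes_RR'$, which gives (2). In (3) the right adjoint is induced by $\Gamma$. It preserves colimits and the unit, and it is linear because $\Gamma$ commutes with the bar constructions computing tensor products over $\Gamma E$.
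\end{proof}

\subsection{Commutative algebras from cobordism categories}\label{sec:weights}

Let $\Cob$ be the $\infty$-category of oriented $0$-manifolds and $1$-dimensional cobordisms. It is the free symmetric monoidal $\infty$-category on a dualizable object $+$, whose dual is $-$ \cite{LurieTFT,Harpaz}. This is the only case of the cobordism hypothesis used in the proofs of our theorems.

Let $\cJ$ be a small symmetric monoidal $\infty$-category. Give $\Fun(\cJ^\op,\bP)$ the Day convolution product, so that its commutative algebras are the lax symmetric monoidal functors. Let $y(j)=\Spc_{/\cJ(-,j)}$ be the representable objects. If $R$ is a ring under $\bP$, a symmetric monoidal functor $Z\colon\cJ\to R$ with $\kappa$-compact values extends along $y$ to a $\bP$-linear ring map
\[\widehat Z\colon\Fun(\cJ^\op,\bP)\longrightarrow R.\]

A lax symmetric monoidal functor $W\colon\cJ^\op\to\bP$ therefore gives a commutative algebra $E=\widehat Z(W)$ in $R$. A $\kappa$-compact object $w\in W(j)$ is a map $y(j)\to W$. It gives a map $Z(j)\to E$ in $R$, and hence a morphism
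\[g_w\colon Z(j)\longrightarrow\un\qquad\text{in }\Mod_E(R).\]
We omit base change from the notation. The morphism $g_w$ depends functorially on $w$, compatibly with finite coproducts, and
\begin{equation}\label{eq:g}
g_{w\cdot w'}\simeq g_w\otimes g_{w'},\qquad g_{u^*w}\simeq g_w\circ Z(u),
\end{equation}
where $u$ is a morphism of $\cJ$ and $u^*=W(u)$.

\subsection{The Wick algebra}

Wick's formula writes a product of two fields as their normally ordered product plus their contraction. We construct a commutative algebra in which this formula holds with a direct sum. It makes a given dualizable object a condensate of the unit, in the sense of Gaiotto and Johnson-Freyd \cite{GJF}.

\begin{proposition}\label{prop:wick}
Let $\cE$ be connected, let $\LFP_\cE\to\bG$ be split, and let $C\in\bG$ be dualizable. There are an extension $\cE\to\cE'$ and a commutative square of rings
\[\xymatrix{\LFP_\cE\ar[r]\ar[d]&\bG\ar[d]\\ \LFP_{\cE'}\ar[r]&\bG'}\]
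with split bottom arrow, such that the images of $C$ and $C^\vee$ in $\bG'$ lie in $\LFP_{\cE'}$.
\end{proposition}
\begin{proof}
\emph{Step 1: the algebra.}
A \emph{matching} of a finite signed set $A$ is a set of disjoint pairs of points of opposite signs, not necessarily covering $A$. Let $Q(A)$ be the set of matchings. Let $\cK\subset\Cob$ consist of the cobordisms in which every component meets the incoming boundary. This is an ordinary category, the downwards walled Brauer category of \cite{SS}. A morphism $u\colon A\to B$ is a matching $m_u$ of $A$ together with a sign-preserving bijection from the unmatched points to $B$. The object $C$ gives a symmetric monoidal functor $Z\colon\cK\to\bG$ with $Z(+)=C$.

A morphism $u\colon A\to B$ gives a partially defined map $Q(A)\to Q(B)$. It is defined on the matchings $m\supset m_u$, and sends $m$ to $m\setminus m_u$. Discarding the pairs which join $A$ to $A'$ gives a map
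\[Q(A\sqcup A')\longrightarrow Q(A)\times Q(A').\]
These maps are natural, since $m\supset m_u\sqcup m_{u'}$ if and only if the two restrictions of $m$ contain $m_u$ and $m_{u'}$. They are also coassociative, cocommutative and counital. So $Q$ is an oplax symmetric monoidal functor to the ordinary category of finite sets and partial maps.

Put $W(A)=\Fun(Q(A),\Spc)$. Pulling back along partial maps, with value $\varnothing$ where they are undefined, makes $W\colon\cK^\op\to\bP$ lax symmetric monoidal. Let $E=\widehat Z(W)$.

\emph{Step 2: the extension.}
The functor $W(u)$ is left Kan extension along the injection $Q(B)\to Q(A)$ which adds $m_u$. With these injections, $Q$ is the presheaf $\coprod_B\cK(-,B)/\Aut(B)$, where $B$ runs over isomorphism classes and the actions are free. Hence
\[E\simeq\bigoplus_{a,b\geq0}\bigl(C^{\otimes a}\otimes(C^\vee)^{\otimes b}\bigr)_{h(S_a\times S_b)},\]
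and the unit of $E$ is the summand $a=b=0$.

Let $\Gamma\colon\bG\to\LFP_\cE$ be the right adjoint. The symmetric tensor category $\cE'=\Gamma E$ contains $\cE$ as a direct summand. It is therefore connected, and $\cE\to\cE'$ is an extension. Put $\bG'=\Mod_E(\bG)$. The map $i\colon\LFP_{\cE'}\to\bG'$ is split by Lemma~\ref{lem:split}(3).

\emph{Step 3: Wick's formula.}
Let $w_\pm$ be the one-point space in $W(\pm)=\Spc$. The set $Q(+\sqcup-)$ has two elements, and $w_+\cdot w_-$ is the coproduct of the two corresponding delta functions. The one supported on the non-empty matching is $\ev^*$ of the unit of $W$. The Hom categories of $\bG'$ are additive, so by \eqref{eq:g} the morphism $\ev_C$ is a direct summand of $g_{w_+}\otimes g_{w_-}$.

Write $g=g_{w_+}\colon C\to\un$, and let $f\colon\un\to C$ be the transpose of $g_{w_-}$. Then $\id_C$ is a retract of $fg$.

\emph{Step 4: descent.}
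The counit $e\colon i\Gamma\to\id_{\bG'}$ is a linear natural transformation, hence is $2$-natural, and $e_\un$ is an equivalence. For $Y\in\bG'$, consider the functor
\[e_C\circ-\colon\Hom(Y,i\Gamma C)\longrightarrow\Hom(Y,C).\]
By Step 3, each map it induces on mapping spaces is a retract of a map induced by $e_\un\circ-$. So the functor is fully faithful. Every object $x$ of its target is a retract of $fgx$, which lies in its image. Its source is idempotent complete, so it is an equivalence. Thus $C\simeq i\Gamma C$. Transposing $f$ and $g$ gives the same conclusion for $C^\vee$.
\end{proof}

\subsection{Adjoining a generating boundary condition}

The Wick construction does not supply adjoints for $f$ and $g$. One categorical level higher we need them, in order to obtain an algebra which is unital and dualizable.

\begin{proposition}\label{prop:boundary}
Let $\LFP^2_\cE\to\bR$ be split, and let $V\in\bR$ be $2$-dualizable. There are a split map $\LFP_\cE\to\bG$, a commutative square of rings
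\[\xymatrix{\LFP^2_\cE\ar[r]\ar[d]&\bR\ar[d]\\ \LFP_{\bG}\ar[r]&\bR'}\]
with split bottom arrow, and an algebra $\cC$ in $\bG$, dualizable as an object, such that $V\simeq\Mod_\cC(\bG)$ in $\bR'$.
\end{proposition}
\begin{proof}
\emph{Step 1: marked cobordisms.}
Put $X=+\sqcup-$, and let $\cJ$ be obtained from $\Cob$ by freely adjoining a morphism $\sigma\colon\varnothing\to X$. As $X$ is self-dual, $\cJ$ can be constructed as the category of free $\Sym(X)$-modules on representable presheaves on $\Cob$. Thus
\[\cJ(j,k)=\coprod_{m\geq0}\Cob(j,k\sqcup X^{\sqcup m})_{hS_m}.\]
These spaces have the homotopy types of countable complexes.

Closing each copy of $X$ by an interval with one marked point identifies $\cJ(\varnothing,\varnothing)$ with the space of closed oriented $1$-manifolds with marked points. It is the free commutative monoid on the connected ones:
\begin{equation}\label{eq:closed}
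\cJ(\varnothing,\varnothing)\simeq\Sym\Bigl(BS^1\sqcup\coprod_{m\geq1}B(\ZZ/m)\Bigr).
\end{equation}
The component $m=1$ is contractible. It consists of the once-marked circle $M_1=\ev\circ\sigma$.

Define $Z\colon\cJ\to\bR$ by $Z(+)=V$ and $Z(\sigma)=\ev_V^R$, the right adjoint of the evaluation. For closed $M$, the endomorphism $Z(M)$ of $\un_\bR$ is an object of $\LFP_\cE$. The counit of $\ev_V\dashv\ev_V^R$ is a morphism
\[\varepsilon\colon Z(M_1)=\ev_V\circ\ev_V^R\longrightarrow\un\qquad\text{in }\LFP_\cE.\]

\emph{Step 2: the lax colimit.}
Put
\[W(i)=\Fun(\cJ,\Spc)_{/\cJ(i,-)}.\]
Postcomposition makes $W$ a functor $\cJ^\op\to\bP$, and Day convolution makes it lax symmetric monoidal. Let $E=\widehat Z(W)$. This is a lax colimit of $Z$, and the next computation is an instance of lax semiadditivity \cite{CDW}.

The unit $\iota\colon y(\varnothing)\to W$ sends a space $T$ over $\cJ(i,\varnothing)$ to the functor $T\times\cJ(\varnothing,-)$ over $\cJ(i,-)$. For each $i$, its right adjoint $p$ is evaluation at $\varnothing$. This preserves colimits and, by countability, $\kappa$-compact objects. It also commutes with postcomposition. Hence $\iota\dashv p$ is an adjunction in $\Fun(\cJ^\op,\bP)$, by the pointwise criterion of \cite{HaugsengLax}. We have $p\iota(T)=T\times\cJ(\varnothing,\varnothing)$, that is,
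\[p\iota\simeq\colim_{M\in\cJ(\varnothing,\varnothing)}y(M).\]

Now apply $\widehat Z$, followed by the right adjoint $\Gamma\colon\bR\to\LFP^2_\cE$. We obtain a ring $\bG_0=\Gamma E$ under $\LFP_\cE$. The map $\LFP_\cE\to\bG_0$ has a linear colimit-preserving right adjoint, again denoted $p$, with
\[p(\un)\simeq A:=\colim_{M\in\cJ(\varnothing,\varnothing)}Z(M).\]
The map $\LFP_{\bG_0}\to\Mod_E(\bR)$ is split by Lemma~\ref{lem:split}(3).

\emph{Step 3: the adjunction.}
Let $t_j$ be the terminal object of $W(j)$, and put $g_j=g_{t_j}$. Then $t_\varnothing$ is the unit and $t_j\cdot t_k\simeq t_{j\sqcup k}$. For $u\colon j\to k$, the unique map $u^*t_k\to t_j$ gives a $2$-morphism
\[c_u\colon g_k\circ Z(u)\longrightarrow g_j\qquad\text{in }\Mod_E(\bR).\]
By uniqueness, the $c_u$ are coherently compatible with composition and disjoint union. They form a twisted field theory in the sense of \cite{JFS}.

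Write $g=g_+\colon V\to\un$, and let $f\colon\un\to V$ be the transpose of $g_-$. The $2$-morphism $c_{\ev}\colon\ev_V\to g\otimes g_-$ transposes to a map $\id_V\to fg$, and $c_{\coev}$ is a map $gf\to\id_\un$. Applying $c$ to the two snake identities in $\Cob$ gives the two triangle identities. Therefore $g\dashv f$.

For closed $M$, the maps $c_M\colon Z(M)\to\un$ in $\bG_0$ assemble to a map of commutative algebras $c\colon A\to\un$. Its adjoint $A\to p(\un)$ is the equivalence of Step 2, because $t_\varnothing$ is terminal.

\emph{Step 4: fixing the values of the circles.}
By \eqref{eq:closed} we have $A\simeq\Sym(Z(M_1)\oplus N)$ for some $N\in\LFP_\cE$. Let $\varphi\colon A\to\un$ be the map of commutative algebras in $\LFP_\cE$ which is $\varepsilon$ on $Z(M_1)$ and zero on $N$. Form the commutative algebra $B=\un\otimes_A\un$ in $\bG_0$, using $c$ on the left and $\varphi$ on the right. Put
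\[\bG=\Mod_B(\bG_0),\qquad\bR'=\Mod_E(\bR)\otimes_{\LFP_{\bG_0}}\LFP_\bG.\]
Since $p$ is linear and preserves colimits, $p(B)\simeq A\otimes_A\un\simeq\un$. Hence $\LFP_\cE\to\bG$ is split. The map $\LFP_\bG\to\bR'$ is split by Lemma~\ref{lem:split}(1).

In $\bR'$ we have $c_{M_1}\simeq\varepsilon$. The $2$-morphism $c_\sigma\colon(g\otimes g_-)\circ\ev_V^R\to\id_\un$ has a mate $r\colon g\otimes g_-\to\ev_V$. The composite $r\circ c_{\ev}$ is the mate of
\[c_\sigma\circ(c_{\ev}\ev_V^R)\simeq c_{M_1}\simeq\varepsilon,\]
so it is the identity of $\ev_V$. Transposing, we find that $\id_V$ is a retract of $fg$.

\emph{Step 5: monadicity.}
Transposing $g\dashv f$ shows that $g_-=f^\vee$ has the right adjoint $g^\vee$. The coevaluation of $V$ also has a right adjoint. Hence so does $f=(\id_V\otimes g_-)\circ\coev_V$. The monad $f^Rf$ is an algebra in $\End_{\bR'}(\un)\subset\bG$. As a $1$-morphism it has the left adjoint $gf$, so it is a dualizable object of $\bG$.

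Let $V_0\in\LFP_\bG\subset\bR'$ be the category of modules over this monad, with free module functor $f_0\colon\un\to V_0$. The action of $f^Rf$ on $f$ gives a morphism $V_0\to V$ carrying $f_0$ to $f$. Fix $Y\in\bR'$. The functor
\[f^R\circ-\colon\Hom(Y,V)\longrightarrow\Hom(Y,\un)\]
preserves geometric realizations. It is conservative, because by Step 4 every $x\in\Hom(Y,V)$ is a retract of the object $f(gx)$ in the image of its left adjoint. So it is monadic \cite[Theorem 4.7.3.5]{HA}.

The same holds for $f_0^R\circ-$, since $\id_{V_0}$ is the realization of the bar resolution. The two monads agree, so $\Hom(Y,V_0)\to\Hom(Y,V)$ is an equivalence. Thus $V_0\simeq V$. We take $\cC$ to be $f^Rf$ or its opposite, according to the side on which modules are taken.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:realization}]
Apply Proposition~\ref{prop:boundary}, and then apply Proposition~\ref{prop:wick} to the object $\cC\in\bG$. The algebra $\cC$ then lies in the full symmetric monoidal subcategory $\LFP_{\cE'}\subset\bG'$. Replace $\bR'$ by $\bR'\otimes_{\LFP_\bG}\LFP_{\bG'}$. By Lemma~\ref{lem:split}, the map $\LFP^2_{\cE'}\to\LFP_{\bG'}$ is conservative and the map $\LFP_{\bG'}\to\bR'$ is fully faithful.
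\end{proof}

\section{The Picard spectrum of $\BrTens_\cE$}\label{sec:picard}

In this section we prove Theorem~\ref{thm:main}. We first create and kill invertible objects in higher rings, as is done for fusion categories in \cite{FST}. We then use the previous section to do the same with extensions of $\cE$.

\subsection{Characters of invertible objects}

For connected $\cE$, put $P_n(\cE)=\pi_{4-n}\pic(\BrTens_\cE)$. By the looping property of Morita categories \cite{Haugseng},
\[P_1=\Pic(\cE),\quad P_2=\Pic(\LFP_\cE),\quad P_3=\Pic(\Tens_\cE),\quad P_4=\Pic(\BrTens_\cE).\]
The functor $\cC\mapsto\Mod_\cC$ identifies $\pic(\Tens_\cE)$ with the components of $\pic(\LFP^2_\cE)$ represented by module categories of $\kappa$-compact algebras.

The action of the stable stems $\pi_n^s$ on homotopy groups gives homomorphisms
\[\chi_n\colon P_n(\cE)\longrightarrow\Hom(\pi_n^s,\CC^\times),\qquad1\leq n\leq4,\]
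which are natural for extensions. Up to sign, these are the maps induced by $\pic(\BrTens_\cE)\to I[4]$. The first four stable stems are $\ZZ/2$, $\ZZ/2$, $\ZZ/24$ and $0$. Theorem~\ref{thm:main} therefore asks for an $\cE$ for which every $\chi_n$ is bijective.

We shall use Thom algebras \cite{ACB}. Let $R$ be a ring, $\pi$ a countable abelian group, and $t\colon H\pi\to\pic(R)$ a map of spectra. The colimit
\[T=\bigoplus_{a\in\pi}t(a)\]
is a commutative algebra in $R$, whose unit is the summand $a=0$, and the composite $H\pi\to\pic(\Mod_T(R))$ is null. If $R=\LFP_S$, then $S\to T$ is a split map of rings. We call $x\in\Pic(R)$ \defterm{strict} if $x\colon\Sph\to\pic(R)$ factors through $H\ZZ$. In that case $x$ becomes trivial over the Thom algebra $\bigoplus_{m\in\ZZ}x^{\otimes m}$.

\begin{lemma}\label{lem:morita}
Let $\cA\in\BrTens_\cE$ be invertible, and let $\bM=\Mod_\cA$, an algebra in $\LFP^2_\cE$.
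\begin{enumerate}
\item The object $\Mod_\bM\in\LFP^3_\cE$ is invertible.
\item Let $\cC$ be an $\cA$-central algebra such that $-\bt_\cA\cC\colon\Mod_\cA\to\Mod_{\cC^e}$ is an equivalence. Then $\cC\colon\cA\to\un$ is an invertible $1$-morphism.
\end{enumerate}
\end{lemma}
\begin{proof}
A $\cB$-central algebra $\cC$, viewed as a $1$-morphism $\cB\to\un$, has a right adjoint \cite[Theorem 2.17]{BJSS}. The unit is $\cC$ as a bimodule between $\cB$ and $\cC^e$. The counit is $\cC$ as a bimodule between $\cC^{\mop}\bt_\cB\cC$ and $\un$. Each is invertible exactly when its underlying bimodule is \cite[Proposition 2.20, Lemma 2.24]{BJSS}.

For (1), take $\cB=\cA\bt\cA^{\bop}$ and $\cC=\cA$. This is the evaluation of $\cA$, so both bimodules are invertible. On module categories they induce the action and evaluation maps
\[\bM^e\to\End(\bM),\qquad\bM^\vee\otimes_{\bM^e}\bM\to\un.\]
So $\bM$ is a Morita equivalence between $\bM^e$ and $\un$, which proves (1).

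In (2) the unit is invertible. So in the homotopy $1$-category the morphism $F=\cC$ has a left inverse $G$. Let $e=FG\in\End(\un)$. Scalars commute with all morphisms, so
\[e\bt\id_\cA=(e\bt\id_\cA)GF=GeF=\id_\cA.\]
Since $\cA$ is invertible, $e=\id_\un$.
\end{proof}

We thus attach to each $x\in P_n(\cE)$, with a chosen representative, an invertible object $\bar x\in\LFP^{n-1}_\cE$. It is $x$ itself for $n\leq2$, its module category for $n=3$, and $\Mod_\bM$ for $n=4$.

\begin{lemma}\label{lem:strict}
Suppose that $\chi_m$ is bijective for all $m<n$, and that $\chi_n(x)=1$. Then $\bar x$ is strict.
\end{lemma}
\begin{proof}
We must show that the restriction of $\bar x$ to $\tau_{\geq1}\Sph$ is null. For $n\leq3$, the hypothesis identifies $\tau_{\geq1}\pic(\LFP_\cE^{n-1})$ with $\tau_{\geq1}(I[n])$. The restriction is therefore classified by an element of
\[[\tau_{\geq1}\Sph,I[n]]=\Hom(\pi_n^s,\CC^\times),\]
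and this element is $\chi_n(x)$.

For $n=4$, the generator of $\pi_1^s$ is sent to the self-braiding of $\bar x$, which equals its dimension $\HH(\bM)\simeq\Mod_{\HH(\cA)}$. This class lies in $\Pic(\Tens_\cE)$. So the restriction lifts to $\pic(\Tens_\cE)[1]\simeq\tau_{\geq1}(I[4])$. The lift is null because $\pi_4^s=0$.
\end{proof}

\subsection{Creating and killing invertible objects}

\begin{proposition}\label{prop:create}
Let $1\leq n\leq4$, and suppose that $\chi_m$ is bijective over $\cE$ for all $m<n$. Then every character $\psi$ of $\pi_n^s$ lies in the image of $\chi_n$ over some extension of $\cE$.
\end{proposition}
\begin{proof}
We may assume $n\leq3$. Put $S=\LFP^{n-1}_\cE$, $J=\tau_{\geq0}(I[n])$ and $\pi=\pi_0J$. By hypothesis $\tau_{\geq1}J\simeq\tau_{\geq1}\pic(S)$. The Postnikov invariant of $J$ therefore gives a map
\[t\colon H\pi\longrightarrow(\tau_{\geq1}J)[1]\longrightarrow\pic(\LFP_S).\]
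Let $S\to T$ be its Thom algebra. Since $t$ becomes null over $T$, the map $\tau_{\geq1}J\to\pic(T)$ extends to $J$. Hence $T$ contains an invertible object $V$ with character $\psi$.

For $n=1$ we take the extension $T$ itself. For $n=2$, Proposition~\ref{prop:wick} places $V$ and its inverse in $\LFP_{\cE'}$.

For $n=3$, the invertible object $V$ is $2$-dualizable. By Propositions~\ref{prop:boundary} and~\ref{prop:wick}, it becomes the image of $\Mod_\cC$ for an algebra $\cC$ which is a dualizable object of $\LFP_{\cE'}$. The evaluation of $\Mod_\cC$ becomes an equivalence under the conservative map of Theorem~\ref{thm:realization}. So $\Mod_\cC$ is invertible, and $\cC\in P_3(\cE')$.

In each case, all the ring maps used induce the identity on the top homotopy group $\CC^\times$ of the Picard spectra. They therefore preserve the character.
\end{proof}

\begin{proposition}\label{prop:kill}
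If $x\in P_n(\cE)$ and $\bar x$ is strict, then $x$ vanishes over some extension of $\cE$.
\end{proposition}
\begin{proof}
Let $T=\bigoplus_{m\in\ZZ}\bar x^{\otimes m}$ be the Thom algebra.

\emph{Case $n=1$.}
The commutative $\ZZ$-graded algebra $K=\Hom_\cE(\un,T)$ has $K_0=\CC$. Its homogeneous non-units generate a proper ideal, with quotient $\CC$ or $\CC[z^{\pm1}]$. So there is an algebra map $K\to\CC$. Let $\cE'$ be the category of modules over $T\otimes_K\CC$ in $\cE$. Since $\Hom_\cE(\un,-)$ preserves colimits, $\cE'$ is connected. It is an extension over which $x$ is trivial.

\emph{Case $n=2$.}
Take $\cE'=T$.

\emph{Case $n=3$.}
Let $\cC$ represent $x$. The map $\LFP_\cE\to T$ is split, and $\Mod_\cC(T)\simeq T$. This equivalence is $-\otimes_\cC V$ for a $\cC$-module $V$, which is dualizable in $T$ because it is an invertible bimodule. Apply Proposition~\ref{prop:wick} to $V$. Then $V$ is a $\cC$-module in $\LFP_{\cE'}$. By Lemma~\ref{lem:split}(2), the functor $-\bt_\cC V\colon\Mod_\cC(\LFP_{\cE'})\to\LFP_{\cE'}$ is an equivalence.

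\emph{Case $n=4$.}
Let $\cA$ represent $x$, and put $\bM=\Mod_\cA$ and $\bR=T$. The map $\LFP^2_\cE\to\bR$ is split, and $\Mod_\bM(\bR)\simeq\bR$. As before, this equivalence is given by a dualizable object $V\in\bR$, with
\[\bM\simeq V\otimes V^\vee\ \text{ as algebras},\qquad V^\vee\otimes_\bM V\simeq\un.\]

We claim that $V$ is $2$-dualizable. Its coevaluation is the unit $\un\to\bM$. Its evaluation is the projection
\[V^\vee\otimes V\longrightarrow V^\vee\otimes_\bM V\simeq\bM\otimes_{\bM^e}(V\otimes V^\vee),\]
which is equivalent to the canonical map $\bM\to\HH(\bM)$. These two morphisms are induction along the maps of tensor categories $\un\to\cA$ and $\cA\to\HH(\cA)$. The category $\cA$ is dualizable \cite[Theorem 2.22]{BJSS}, so $\cA$ and $\HH(\cA)$ are $\kappa$-compact. Both morphisms therefore have right adjoints, which proves the claim.

Proposition~\ref{prop:boundary} now gives a split map $\LFP_\cE\to\bG$ and an algebra $\cC$ in $\bG$, dualizable as an object, with $V\simeq\Mod_\cC(\bG)$ in $\bR'$. The functor $\LFP_\bG\to\bR'$ is fully faithful and symmetric monoidal. So $\bM\simeq V\otimes V^\vee$ comes from an equivalence of $\bG$-linear monoidal categories
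\[\Mod_\cA(\bG)\simeq\End(\Mod_\cC(\bG))\simeq\Mod_{\cC^e}(\bG).\]
On endomorphisms of the units, this gives an equivalence of $E_2$-algebras $\cA\simeq\rZ_1(\cC)$. Thus $\cC$ is an $\cA$-central algebra in $\bG$, and the displayed equivalence is $-\otimes_\cA\cC$.

Finally, apply Proposition~\ref{prop:wick} to $\cC$. A central structure is an action of $\cA$ on $\cC$ in the category of algebras. It is therefore carried along by $\bG\to\bG'$, and it restricts to the full symmetric monoidal subcategory $\LFP_{\cE'}$. The resulting functor
\[-\bt_\cA\cC\colon\Mod_\cA(\LFP_{\cE'})\longrightarrow\Mod_{\cC^e}(\LFP_{\cE'})\]
becomes an equivalence over $\bG'$. By Lemma~\ref{lem:split}(2) it is already an equivalence. By Lemma~\ref{lem:morita}(2), $\cC$ trivializes $\cA$ in $\BrTens_{\cE'}$.
\end{proof}

\subsection{Construction of the coefficient category}

An extension may create new invertible objects, so we iterate. The argument is the usual construction of an existentially closed object (compare \cite{BSY}).

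\begin{lemma}\label{lem:chain}
Let $(\cE_\xi)_{\xi<\lambda}$ be a non-empty well-ordered chain of extensions, with colimit $\cE$.
\begin{enumerate}
\item The category $\cE$ is connected, and each $\cE_\xi\to\cE$ is an extension.
\item If $\lambda=\kappa$, every element of $P_n(\cE)$ comes from some $P_n(\cE_\xi)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $i_{\xi\zeta}\colon\cE_\xi\to\cE_\zeta$ for the transition functors and $r_{\xi\zeta}$ for their right adjoints. The category $\cE$ is the limit of the $\cE_\xi$ along the $r_{\xi\zeta}$ \cite[Section 5.5.3]{HTT}. These functors preserve colimits, so the projections $\cE\to\cE_\xi$ do as well. The left adjoint of the projection sends $a$ to the compatible family $(\colim_\zeta r_{\eta\zeta}i_{\xi\zeta}a)_\eta$. It follows that $\un_\cE$ is compact-projective and that $\End(\un_\cE)=\colim_\zeta\End(\un_{\cE_\zeta})=\CC$. This proves (1).

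If $\lambda=\kappa$, the $2$-category of $\kappa$-compact objects of $\LFP_\cE$ is the colimit of the corresponding $2$-categories for the $\cE_\xi$. A representative of an element of $P_n(\cE)$, together with witnesses of its invertibility, consists of finitely many categories, functors and natural isomorphisms, subject to finitely many equations. The categories are built from dualizable objects and dualizable modules by relative tensor products \cite[Theorem 2.26]{BJSS}. They are therefore $\kappa$-compact, and the data descend to some $\cE_\xi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A \emph{problem} over a connected symmetric tensor category is an element of some $P_n$ or a character of some $\pi_n^s$, with $1\leq n\leq4$. It is \emph{solved} over an extension if the element vanishes there, or if the character lies in the image of $\chi_n$ there. A solved problem remains solved over further extensions. The problems form a set, because invertible objects are $\kappa$-compact.

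Put $\cE_0=\Vect$. Given $\cE_\xi$, well-order its problems and treat them in turn. If the current problem is solved over some extension of the category constructed so far, pass to such an extension. Otherwise do nothing. Take colimits at limit stages, using Lemma~\ref{lem:chain}(1), and call the result $\cE_{\xi+1}$. Continue for all $\xi<\kappa$, again taking colimits at limit stages, and let $\cE$ be the colimit.

Suppose that a problem over $\cE$ is solved over some extension $\cE'$. By Lemma~\ref{lem:chain}(2) the problem comes from some $\cE_\xi$. When it was treated, $\cE'$ was an extension of the current category, so the problem was solved at that stage. It is therefore solved over $\cE$.

We now argue by induction on $n$. Suppose that $\chi_m$ is bijective over $\cE$ for $m<n$. By Proposition~\ref{prop:create} and the previous paragraph, $\chi_n$ is surjective. By Lemma~\ref{lem:strict}, Proposition~\ref{prop:kill} and the previous paragraph, it is injective.
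\end{proof}

\section{The Witt group and Reshetikhin--Turaev theories}

We now return to finite braided tensor categories, and close with some questions.

\begin{proof}[Proof of Theorem~\ref{thm:RT}]
The category $\cA$ is invertible by \cite[Theorem 1.1]{BJSS}, so $\cA\bt\cE$ is invertible in $\BrTens_\cE$. By Theorem~\ref{thm:main}, the classes of invertible $1$-morphisms $\cC\colon\cA\bt\cE\to\cE$ form a non-empty torsor over $\ZZ/24$. For each of them, the central structure $\cA\bt\cE\to\rZ_1(\cC)$ is an equivalence \cite[Theorem 2.26]{BJSS}. This proves (1).

The underlying tensor category of $\cC$ is an endomorphism of the unit of $\BrTens_\cE$. It is the composite of the regular central algebra $\cE\to\cA\bt\cE$ with the invertible $1$-morphism $\cC$. If $\cA$ is semisimple, the regular central algebra comes by base change from $\BrFus$, where all $1$-, $2$- and $3$-morphisms have adjoints \cite{BJS}. So the composite lies in the maximal sub-$4$-category with adjoints. Hence $\cC$ is fully dualizable in $\End(\un)=\Tens_\cE$.
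\end{proof}

\begin{remark}\label{rem:surfaces}
Let $H\in\cE$ be the value on a closed framed surface of the TFT defined by $\cC$ in Theorem~\ref{thm:RT}(2). The tensor category $\cC^e$ is Morita equivalent to $\cA\bt\cE$, whose TFT is obtained by base change from that of the fusion category $\cA$ \cite{DSS}. So the algebra $D=H\otimes H^\vee$ is a finite-dimensional algebra in $\Vect\subset\cE$. It satisfies $D\otimes D^\op\simeq\End(D)$, so it is zero or a matrix algebra. A system of matrix units writes $H$ as a finite sum of copies of an invertible object. By Theorem~\ref{thm:main}, the only invertible objects of $\cE$ are the unit and an odd line. Thus $H$ is a super vector space.
\end{remark}

\begin{remark}
For a single non-degenerate braided fusion category $\cA$, no transfinite induction is needed. Over $\Vect$ the groups $P_1$ and $P_2$ vanish, the latter by \cite{SteDual}. The tensor category $\HH(\cA)$ is invertible and multifusion, hence Morita trivial \cite[Section 4]{BJSS}. As in Lemma~\ref{lem:strict}, the obstruction to strictness therefore lifts to
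\[[\tau_{\geq1}\Sph,H\CC^\times[4]]=[H\ZZ,H\CC^\times[5]],\]
which is zero \cite[Section 1]{FST}. So Proposition~\ref{prop:kill} applies directly. One Thom algebra, one lax colimit and one Wick algebra give a symmetric tensor category which trivializes $\cA$ and has $\Vect$ as a direct summand.
\end{remark}

\begin{remark}
Theorem~\ref{thm:main} answers the analogue over $\cE$ of \cite[Question 4.9]{BJSS}. It also determines the spectrum formed by the Picard groupoids of the $\alg_k(\LFP_\cE)$, which is the subject of \cite[Question 4.10]{BJSS}. For $k\geq3$ an $E_k$-algebra in $\LFP_\cE$ is commutative, and an invertible commutative algebra is trivial \cite{SVD}. So no further homotopy groups appear.
\end{remark}

Our results do not compute $\Pic(\BrTens)$ over $\Vect$ itself. The category $\cE$ is large and depends on choices, and we have not shown that it is abelian or generated by dualizable objects. It is natural to ask how far it can be improved.

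\begin{question}
Can $\cE$ be chosen cp-rigid? Can the tensor categories in Theorem~\ref{thm:RT}(2) be chosen rigid and separable over $\cE$, so that they give state sums for the $3$-manifold invariants?
\end{question}

\begin{question}
Which Witt classes vanish over a connected symmetric tensor category that is abelian and has an exact tensor product?
\end{question}

\end{document}
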